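\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\h}{\mathfrak h}
\newcommand{\F}{\mathfrak F}
\newcommand{\Al}{\mathfrak A}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\VV}{\mathcal V}
\newcommand{\UU}{\mathcal U}
\newcommand{\Ss}{\mathcal S}
\newcommand{\XX}{\mathcal X}
\newcommand{\bn}{\mathbf n}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bU}{\mathbf U}
\newcommand{\La}{\Lambda}
\newcommand{\ld}{\lambda}
\newcommand{\s}{\sigma}
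\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\Wc}{\mathring W}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}

\title[Quantum $O(N)$ linear sigma model in real time]
{Quantum $O(N)$ linear sigma model in real time\\ and its large $N$ expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $O(N)$-invariant $P(\phi)_2$ quantum field theories out of equilibrium, with no ultraviolet cutoff. We first solve the renormalized mean-field (time-dependent Hartree) equation globally in time. For product initial states, we then prove that the real-time correlation functions converge to those of this equation and have an asymptotic expansion to all orders in $1/N$. This holds at any coupling, on any bounded time interval, and on the whole line. Reduced states converge in trace norm at the optimal rate $1/N$. For the quartic interaction, we also obtain convergence in the energy space for correlated initial states, such as the interacting vacuum before a mass quench.
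\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantum $O(N)$ linear sigma model}

This paper is about $N$ real scalar quantum fields on the line with an $O(N)$-invariant polynomial self-interaction. In the model case of a quartic interaction, the fields obey the canonical commutation relations and the equations
\begin{equation}\label{Q1}
(\dt^2+m^2-\partial_x^2)\phi_j=-\mu\phi_j-\frac{\ld}{N}\sum_{k=1}^N\wick{\phi_k^2\phi_j},\qquad j=1,\dots,N.
\end{equation}
Here $m,\ld>0$ and $\mu\in\R$, and Wick ordering refers to the free vacuum of mass $m$. The problem is to describe, as $N\to\infty$, the evolution of a state far from equilibrium. The expected answer is that each component solves
\begin{equation}\label{Q2}
(\dt^2+m^2-\partial_x^2)\phi=-\big(\mu+\ld\jb{\wick{\phi^2}}\big)\phi,
\end{equation}
where the bracket is the expectation in the initial state. We prove this, together with the full $1/N$ expansion. See Theorems \ref{THM:2} and \ref{THM:3}.

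Since the work of Cooper and Mottola \cite{CM}, equation \eqref{Q2} and its $1/N$ corrections have been a standard non-perturbative tool for quantum fields out of equilibrium. They are used to study particle production \cite{CHK,BVH}, quantum quenches \cite{SC}, and thermalization \cite{Ber}. In these works they come from a formal saddle point argument. The dynamics \eqref{Q1} has been under mathematical control since \cite{GJ,Seg}, but we know of no derivation of \eqref{Q2} from it. The closest rigorous results are of three kinds.

The first kind is Euclidean. Kupiainen \cite{Kup} proved that the $1/N$ expansion of the pressure is asymptotic. Shen, Smith, Zhu, and Zhu \cite{SSZZ,SZZ} studied the large $N$ limit and its corrections by stochastic quantization. Delgadino and Smith \cite{DS} identified the limiting measure on $\R^2$ at all couplings. These works concern equilibrium, or the auxiliary Langevin time.

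The second kind concerns classical random fields in real time. Liu, Liu, and Oh \cite{LLO} derived the analogue of \eqref{Q2} from a system of $N$ singular stochastic wave equations on the two-dimensional torus; see also \cite{CLL}. Their paper is our starting point.

The third kind concerns other limits of quantum dynamics. In the classical limit of $P(\phi)_2$ fields \cite{Hepp,AZ}, the quantum fluctuations that enter \eqref{Q2} disappear. For non-relativistic bosons, the mean-field limit and its corrections are well understood; see \cite{Hepp,GV,RoS,KP,LNS,BPPS}. The hypotheses made there on the pair interaction fail for \eqref{Q1}, as we explain below.

\subsection{Large $N$ expansion of the dynamics}

Let $\F$ be the symmetric Fock space over $L^2(\R)$, with vacuum $\Omega$ and number operator $\bn$. Let $H_0=d\Gamma(\omega)$, where $\omega(k)=(m^2+k^2)^{1/2}$, and let
\[
\phi(x)=\int\big(a(k)e^{ikx}+a^*(k)e^{-ikx}\big)\frac{dk}{\sqrt{4\pi\omega(k)}},\qquad \pi(x)=i[H_0,\phi(x)].
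\]
To include mixed states, we take $\h=\F\otimes\mathfrak K$ as the state space of one component. Here $\mathfrak K$ is any separable Hilbert space, on which the above operators act trivially. Set
\[
\La=1+\bn,\qquad \h^a=D(\La^a),\qquad \h^\infty=\bigcap_a\h^a.
\]
We call $\psi\in D(H_0)$ \emph{regular} if $\psi$ and $H_0\psi$ belong to $\h^\infty$.

Fix a real polynomial $P(y)=\sum_{d=1}^D\ld_dy^d$ with $D\ge2$ and $\ld_D>0$. Fix also $g\in C_c^\infty(\R;[0,1])$; this spatial cutoff is removed in Theorem \ref{THM:3}. On $\h^{\otimes N}$, consider
\begin{equation}\label{HN}
H_N=H_{0,N}+V_N,\qquad H_{0,N}=\sum_{j=1}^N(H_0)_j,\qquad
V_N=\sum_{d=1}^D\frac{\ld_d}{N^{d-1}}\int g\,\wick{\Big(\sum_{j=1}^N\phi_j^2\Big)^d}\,dx.
\end{equation}
This operator is essentially self-adjoint (Lemma \ref{LEM:Nel}). Equation \eqref{Q1} corresponds to $P(y)=\frac\mu2y+\frac\ld4y^2$.

Write $A(x)=\wick{\phi(x)^2}$ and $A(f)=\int f(x)A(x)\,dx$. The mean-field equation is
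\begin{equation}\label{MF}
i\dt\psi=h(t)\psi,\qquad h(t)=H_0+A(f(t)),\qquad f=gP'(\s),\qquad \s(t,x)=\jb{\psi(t),A(x)\psi(t)}.
\end{equation}

\begin{theorem}\label{THM:1}
Let $\psi_0$ be a regular unit vector. Then \eqref{MF} has a unique mild solution $\psi\in C(\R;\h^1)$ with $\psi(0)=\psi_0$. It is regular at all times, $\psi\in C^1(\R;\h^a)$ for every $a$, and $f\in C^1(\R;L^2)$. Moreover, $h(t)$ generates a unitary propagator $U(t)$, and $U(t)$, $U(t)^*$ are strongly continuous on every $\h^a$.
\end{theorem}

The Heisenberg field $\phi(t,x)=U(t)^*\phi(x)U(t)$ then solves
\begin{equation}\label{MF2}
(\dt^2+m^2-\partial_x^2)\phi=-2gP'(\s)\phi,\qquad \s=\jb{\psi_0,\wick{\phi^2}\psi_0},
\end{equation}
which is \eqref{Q2} in the quartic case.

We now state the main result. Let $O$ be an operator on $\h^{\otimes r}$, viewed as acting on the first $r$ components. We set
\[
O_N(t)=e^{itH_N}Oe^{-itH_N},\qquad O_{\rm mf}(t)=(U(t)^*)^{\otimes r}\,O\,U(t)^{\otimes r}.
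\]
We call a bounded operator $O$ \emph{admissible} if it preserves $\bigcap_aD((\La_1+\dots+\La_r)^a)$. The Weyl operators $e^{i(\phi_j(e)+\pi_j(e'))}$, with real $e,e'\in C_c^\infty(\R)$, are admissible, and so are their products.

\begin{theorem}\label{THM:2}
Let $\psi_0$ be a regular unit vector, $r\in\N$, and $T>0$.

\smallskip\noindent
\textup{(i)} Let $O^1,\dots,O^n$ be admissible and $|t_1|,\dots,|t_n|\le T$. There are numbers $c_l$, independent of $N$, such that for every $L\ge0$ and $N\ge r$,
\begin{equation}\label{exp}
\Big|\big\langle\psi_0^{\otimes N},O^1_N(t_1)\cdots O^n_N(t_n)\psi_0^{\otimes N}\big\rangle-\sum_{l=0}^L\frac{c_l}{N^l}\Big|\le\frac{C_L}{N^{L+1}}.
\end{equation}
The leading coefficient is $c_0=\jb{\psi_0^{\otimes r},O^1_{\rm mf}(t_1)\cdots O^n_{\rm mf}(t_n)\psi_0^{\otimes r}}$.

\smallskip\noindent
\textup{(ii)} The reduced density matrix $\gamma_N^{(r)}(t)$ of $e^{-itH_N}\psi_0^{\otimes N}$ on $\h^{\otimes r}$ satisfies
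\[
\sup_{|t|\le T}\Tr\Big|\gamma_N^{(r)}(t)-\big(|\psi(t)\rangle\langle\psi(t)|\big)^{\otimes r}\Big|\le\frac CN.
\]
This rate cannot be improved in general.
\end{theorem}

There is no smallness assumption, and $\psi_0$ need not be Gaussian. The coefficients $c_l$ are given by the recursion \eqref{rec}.

We turn to infinite volume. For a bounded open interval $I$, let $\Al(I)$ be the von Neumann algebra generated by the Weyl operators with $e,e'$ supported in $I$. Let $O\in\Al(I)^{\otimes N}$, and let $I'$ be a bounded open interval containing $\overline I+[-|t|,|t|]$. If $g=1$ on $I'$, then $O_N(t)$ belongs to $\Al(I')^{\otimes N}$ and does not depend on $g$. This is the finite propagation speed theorem of \cite{Seg,GJ}; its proof by Trotter's formula does not involve the number of components. It defines the dynamics $\alpha_t^N(O)$ of the theory without cutoffs.

A state $\varrho$ on $\bigcup_I\Al(I)$ is \emph{locally regular} if, on each $\Al(I)$, it is the vector state of some regular $\psi_0$. The vector $\psi_0$ and the space $\mathfrak K$ may depend on $I$.

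\begin{theorem}\label{THM:3}
Let $\varrho$ be locally regular, and let $O^1,\dots,O^n$ be Weyl operators of the first $r$ components. Then
\[
\varrho^{\otimes N}\big(\alpha^N_{t_1}(O^1)\cdots\alpha^N_{t_n}(O^n)\big)
\]
has the expansion \eqref{exp}. Its coefficients are those of Theorem \ref{THM:2} for any $g$ and $\psi_0$ such that $g=1$ and $\psi_0$ represents $\varrho$ on a large enough interval. On any bounded region of space-time, the corresponding functions $\s$ coincide once the interval is large enough. They thus define a global solution of \eqref{MF2} with $g\equiv1$.
\end{theorem}

\begin{remark}
The usual initial states are locally regular. The free vacuum of mass $m$ describes a sudden quench to the squared mass $m^2+\mu$, which may be negative. In this case $\s$ does not depend on $x$, and \eqref{Q2} takes the form familiar from \cite{CM,SC}:
\[
\ddot u_k+\big(\omega(k)^2+\mu+\ld\s(t)\big)u_k=0,\qquad \s(t)=\int\Big(|u_k(t)|^2-\frac1{2\omega(k)}\Big)\frac{dk}{2\pi}.
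\]
Coherent states with any smooth profile are locally regular, as one sees by cutting off the profile. So are the free thermal states. These are averages of coherent states over a smooth Gaussian profile, and one takes $\mathfrak K$ to be the $L^2$-space of that profile.
\end{remark}

Three ideas in our proof have counterparts in \cite{LLO}. First, the limiting equation is globalized through an energy in which an expectation replaces the average over components. Second, rough factors that sit on independent copies of the field can be multiplied without renormalization. Third, the $N$-component system is compared with independent copies of the limit, and orthogonality between the copies gains a factor $N^{-1/2}$ for each centered average.

The comparison in \cite{LLO} is pathwise, and it has no direct quantum analogue: the two Heisenberg fields do not commute, and there is no event of large probability on which to work. We compare state vectors instead. We regard the $N$ components as $N$ bosons whose one-body space is the entire Fock space $\F$. Their pair interaction $\int gA(x)\otimes A(x)\,dx$ is finite by the second idea. However, it grows like $\bn\otimes\bn$, so it is not bounded relative to the free energy, even as a form. We therefore measure regularity by powers of $\La$, and we arrange that all unbounded operators fall on an approximate solution.

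The scheme of expanding around a quadratic fluctuation dynamics is due to Hepp \cite{Hepp} and Ginibre and Velo \cite{GV}; see \cite{LNS,BPPS} for fixed particle number. We use a non-unitary form of the excitation map of \cite{LNS}, modeled on Dyson's spin wave representation \cite{Dys}. It turns the third idea into an exact identity, and it makes the generator a polynomial in $N^{-1/2}$.

\subsection{Large $N$ limit in the energy space}

Theorem \ref{THM:2} deals with bounded observables and product states. For the quartic model we also control the energy, and we allow correlated data. Let $p=p(t)=|\psi(t)\rangle\langle\psi(t)|$ and $q=1-p$. Define
\[
\EE_t[\Psi]=\sum_{j=1}^N\big\|(1+H_0)_j^{1/2}q(t)_j\Psi\big\|^2,\qquad
\VV_N(t)=H_N-\sum_{j=1}^Nh(t)_j+\frac\ld4(N-1)\int g\s^2dx.
\]
Thus $\EE_t$ is the total free energy of the components that have left the mean-field state, plus their number.

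\begin{theorem}\label{THM:4}
Let $P(y)=\frac\mu2y+\frac\ld4y^2$ with $\ld>0$, and let $\psi_0$ be a regular unit vector. Let $\Psi_N$ be unit vectors in the form domain of $H_N$ such that $\EE_0[\Psi_N]$ and $\jb{\Psi_N,\VV_N(0)\Psi_N}$ are bounded above uniformly in $N$. Set $\Psi_N(t)=e^{-itH_N}\Psi_N$. Then, for every $T>0$,
\[
\sup_N\sup_{|t|\le T}\EE_t[\Psi_N(t)]<\infty,\qquad
\sup_{|t|\le T}\Big\|\frac1N\sum_{j=1}^N\jb{\Psi_N(t),A(x)_j\Psi_N(t)}-\s(t,x)\Big\|_{L^2_x}\les N^{-\frac12}.
\]
The hypothesis holds for $\Psi_N=\psi_0^{\otimes N}$, and in this case $N^{-\frac12}$ can be replaced by $N^{-1}$.
\end{theorem}

The proof is a Gronwall argument for a modulated energy. It builds on Pickl's counting method \cite{Pic,KP} and on the kinetic estimates of Nam and Napi\'orkowski \cite{NN}. Two points are specific to fields. The interaction among the excited components is not positive, and we control it by a form of Nelson's bound that is uniform in their number. In addition, $h(t)$ is in general unbounded below, because the effective squared mass may be negative. We compensate for this with finitely many squared field modes, which commute with the interaction.

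\begin{remark}
Take $\h=\F$ and $\psi_0=\Omega$, and let $H_N^0$ be the Hamiltonian with $\mu=0$. Suppose that $\jb{\Psi_N,H_N^0\Psi_N}\le C$, as is the case for a ground state. Then $\jb{\Psi_N,H_{0,N}\Psi_N}\les1$ by Lemma \ref{LEM:Nel}\,(ii), and $\VV_N(0)=H_N^0-H_{0,N}$. Hence Theorem \ref{THM:4} applies, for any $\mu$, to a quench from the interacting vacuum with spatial cutoff $g$.
\end{remark}

\begin{remark}
Our constants depend on $T$, and we say nothing about times that grow with $N$. The restriction to one space dimension is used in Lemma \ref{LEM:W}. We do not treat the corresponding problem in two space dimensions.
\end{remark}

\section{Notations and preliminary lemmas}

\subsection{Notations}

Constants may depend on $m,P,g,\psi_0,r,T$ and on the observables. They do not depend on $N$ unless we say so. Inner products are antilinear in the first entry.

The tensor factors of an operator $S$ on $\h^{\otimes k}$ are called its \emph{legs}. For distinct indices, $S_{j_1\cdots j_k}$ denotes $S$ acting on the components $j_1,\dots,j_k$. A vector in $\h^{\otimes k}$ is \emph{smooth} if it lies in the domain of every power of $\La_1+\dots+\La_k$. Smooth vectors carry the resulting Fr\'echet topology.

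Mild solutions are defined by Duhamel's formula for the free group. We write $(y)_j=y(y-1)\cdots(y-j+1)$.

\subsection{Wick polynomials and the Hamiltonian}

For $\vec d\in\N^k$, define on $\h^{\otimes k}$
\[
W_{\vec d}(f)=\int f(x)\,\wick{\phi(x)^{2d_1}}\otimes\dots\otimes\wick{\phi(x)^{2d_k}}\,dx.
\]

\begin{lemma}\label{LEM:W}
For $1<s\le2$ and $a_1,\dots,a_k\in\R$, we have
\begin{equation}\label{W1}
\Big\|\prod_i\La_i^{a_i}\;W_{\vec d}(f)\prod_i\La_i^{-a_i-d_i}\Big\|\les\|f\|_{L^s}.
\end{equation}
In particular, for $2\le s'<\infty$ and $a\in\R$,
\begin{equation}\label{W2}
\|\jb{u,A(x)v}\|_{L^{s'}_x}\les\|\La^{-a}u\|\,\|\La^{a+1}v\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $n=2(d_1+\dots+d_k)$. The operator $W_{\vec d}(f)$ is a finite sum of Wick monomials with kernels
\[
c\,\widehat f(\pm k_1\pm\dots\pm k_n)\prod_l\omega(k_l)^{-1/2}.
\]
Each monomial shifts every particle number by a fixed amount. On the sector with $n_i$ particles in the $i$th leg, its norm is at most $C\prod_i(1+n_i)^{d_i}$ times the $L^2$-norm of the kernel; see \cite[Theorem X.44]{RS}. The square of this $L^2$-norm is $c\int|\widehat f|^2(\omega^{-1})^{*n}$.

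Since $\omega^{-1}\in L^\beta$ for all $1<\beta\le\infty$, the same holds for $(\omega^{-1})^{*n}$. The H\"older and Hausdorff--Young inequalities now give \eqref{W1}, and \eqref{W2} follows by duality.
\end{proof}

Let $\phi_\kappa$ be the field restricted to momenta $|k|\le\kappa$. By the same proof, the error made in replacing $\phi$ by $\phi_\kappa$ obeys \eqref{W1} and \eqref{W2} with an extra factor $\kappa^{-\delta}$, for some $\delta>0$. This justifies computing with $A(x)$ pointwise. For example, if $f\in L^2\cap L^4$ and $d_i=1$, then taking the expectation of the $i$th leg of $W_{\vec d}(f)$ in $\psi\in\h^\infty$ removes that leg and multiplies $f$ by $\jb{\psi,A(x)\psi}$.

\begin{lemma}\label{LEM:Nel}
\textup{(i)} The operator $H_N$ is essentially self-adjoint on $C^\infty(H_{0,N})$. Its domain contains every smooth vector of $D(H_{0,N})$, and $H_N\ge\frac12H_{0,N}-C_N$.

\noindent
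\textup{(ii)} For $\ld,\eps>0$, there is $C$ such that, for all $n\in\N$, on smooth vectors of $\h^{\otimes n}$,
\[
\frac\ld{4n}\int g\,\wick{\Big(\sum_{j\le n}\phi_j^2\Big)^2}\,dx\ge-\eps\sum_{j\le n}\bn_j-C.
\]
\end{lemma}

\begin{proof}
This is Nelson's argument \cite{Nel,Sim}; its uniformity in $n$ is also used in \cite{DS}. We may ignore $\mathfrak K$. In the Schr\"odinger representation, $V=V_N$ is a polynomial of degree $2D$ in Gaussian variables. Let $V^\kappa$ be its version with $\phi_\kappa$, and let $v_\kappa\les\log\kappa$ be the variance of $\phi_\kappa(x)$. For fixed $N$ and all $\kappa\ge2$,
\begin{equation}\label{N1}
V^\kappa\ge-C(\log\kappa)^D,\qquad\|V-V^\kappa\|_{L^2}\le C\kappa^{-\delta}.
\end{equation}
Hypercontractivity gives $\|V-V^\kappa\|_{L^\beta}\le C\beta^D\kappa^{-\delta}$ for $\beta\ge2$. Hence the event $V<-C(\log\kappa)^D-1$ has probability at most $C\exp(-c\kappa^{\delta/D})$. It follows that $\mathbb E\,e^{-aV}<\infty$ for all $a>0$.

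Gross's inequality \cite{Gro} states that $\mathbb E|F|^2\log|F|^2\le2\jb{F,\sum\bn_jF}$ when $\|F\|=1$. Together with the entropy inequality, it yields
\begin{equation}\label{N2}
V\ge-\frac2a\sum_j\bn_j-\frac1a\log\mathbb E\,e^{-aV}.
\end{equation}

A generator of a hypercontractive semigroup, perturbed by $V\in\bigcap_{\beta<\infty} L^\beta$ with all $e^{-aV}$ integrable, is essentially self-adjoint on its $C^\infty$-vectors in $D(V)$; see \cite[Theorem X.58]{RS}. Since $m\bn\le H_0$, all of $C^\infty(H_{0,N})$ lies in $D(V)$ by \eqref{W1}. The claim on the domain follows from \eqref{W1} by a spectral cutoff in $H_{0,N}$. The lower bound follows from \eqref{N2}. This proves (i).

For (ii), we check that \eqref{N1} holds uniformly in $n$. The first bound follows from
\[
\wick{|\phi_\kappa|^4}=\big(|\phi_\kappa|^2-(n+2)v_\kappa\big)^2-2(n+2)v_\kappa^2.
\]
For the second, the variance of $\int g(\wick{|\phi|^4}-\wick{|\phi_\kappa|^4})$ equals $n(n+2)/3$ times its value for $n=1$. Now apply \eqref{N2} with $a=2/\eps$.
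\end{proof}

\subsection{Linear evolution}

\begin{lemma}\label{LEM:lin}
Let $M\ge1$ be self-adjoint, and let $X(t)$ be symmetric on $C^\infty(M)$ and preserve this space. Suppose that, for each $j\ge0$, the operator $\ad_M^j(X(t))M^{-1}$ is bounded and strongly continuous in $t$. Then $i\dt u=X(t)u$ has a unique unitary propagator. It is strongly continuous on each $D(M^a)$, and solutions with data in $C^\infty(M)$ belong to $C^1(\R;D(M^a))$ for all $a$.
\end{lemma}

\begin{proof}
Let $\Pi=\mathbf 1_{M\le R}$ and $X^R=\Pi X\Pi$. For $a\in\N$, we have
\[
[M^a,X]=\sum_{j=1}^a\binom aj\ad_M^j(X)M^{a-j}.
\]
Hence a solution of $(\dt+iX^R)u=F$ satisfies
\begin{equation}\label{L1}
\Big|\frac d{dt}\|M^au\|\Big|\le C_a\sum_{j=1}^a\|\ad_M^j(X)M^{-1}\|\,\|M^au\|+\|M^aF\|,
\end{equation}
uniformly in $R$. For $a=0$ the sum is empty. We also have
\begin{equation}\label{L2}
\|(X-X^R)u\|\les R^{-1}\|M^2u\|.
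\end{equation}
By \eqref{L1} and \eqref{L2}, the truncated solutions with data in $C^\infty(M)$ are bounded in every $D(M^a)$ and form a Cauchy family for $a=0$. By interpolation, they converge in every $D(M^a)$, locally uniformly in time. Uniqueness and unitarity follow from the symmetry of $X$.
\end{proof}

Taking $M=\La$ and $X=\phi(e)+\pi(e')$ shows that Weyl operators are admissible.

\begin{lemma}\label{LEM:Duh}
Let $\Theta$ be continuous in $t$ with values in the smooth vectors of $\h^{\otimes N}$, and let $F\in C(\R;\h^{\otimes N})$. Suppose that $i\dt\Theta=H_{0,N}\Theta+V_N\Theta+F$ in the mild sense. Then
\[
\|\Theta(t)-e^{-i(t-s)H_N}\Theta(s)\|\le\Big|\int_s^t\|F(t')\|\,dt'\Big|.
\]
\end{lemma}

\begin{proof}
The function $\Theta_\delta=(1+\delta H_{0,N})^{-1}\Theta$ is $C^1$ and takes values in $D(H_N)$. It satisfies
\[
(i\dt-H_N)\Theta_\delta=(1+\delta H_{0,N})^{-1}(V_N\Theta+F)-V_N\Theta_\delta.
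\]
Since $H_0$ commutes with $\La$, the bound \eqref{W1} shows that the right-hand side tends to $F$ locally uniformly as $\delta\to0$. Duhamel's formula for $H_N$ gives the claim.
\end{proof}

\section{Well-posedness of the mean-field equation}

\begin{proof}[Proof of Theorem \ref{THM:1}]
Let $\Pi=\mathbf 1_{\La\le R}$, and replace $A(x)$ by $A^R(x)=\Pi A(x)\Pi$ throughout \eqref{MF}. By Lemma \ref{LEM:W}, the nonlinearity is now a bounded polynomial map on $\h$. The norm is conserved and $\psi_0\in D(H_0)$, so there is a global classical solution $\psi^R$. It conserves the energy
\[
\jb{\psi^R,H_0\psi^R}+\int gP(\s^R)\,dx,
\]
whose initial value is bounded uniformly in $R$.

Since $P$ is bounded below, it follows that $\|\La^{1/2}\psi^R(t)\|\les1$. By \eqref{W2}, $\s^R$ is then bounded in $L^{s'}$ for all $2\le s'<\infty$. Thus $\|f^R(t)\|_{L^2}\les1$ for all $t$ and $R$.

Each $\ad_\La^j(A(f))$ is a combination of the Wick monomials of $A(f)$. Hence \eqref{L1} applies with $M=\La$ and $X=e^{itH_0}A(f^R)e^{-itH_0}$, and gives
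\[
\|\La^a\psi^R(t)\|\le e^{C_a|t|}\|\La^a\psi_0\|.
\]
The vector $\zeta^R=i\dt\psi^R$ is a mild solution of
\[
(\dt+ih^R)\zeta^R=A^R(\dot f^R)\psi^R,\qquad \dot f^R=gP''(\s^R)\dot\s^R.
\]
By \eqref{W2}, we have $\|\dot f^R\|_{L^2}\les\|\zeta^R\|\,\|\La\psi^R\|$. We apply \eqref{L1}, first with $a=0$ and then with general $a$. Since $\psi_0$ is regular, this bounds $\zeta^R$ in every $\h^a$ on $[-T,T]$, uniformly in $R$.

For $R'\ge R$, put $\Delta=\|\psi^R-\psi^{R'}\|+\|\zeta^R-\zeta^{R'}\|$. The bounds above, together with \eqref{W2} and \eqref{L2}, give
\[
\|f^R-f^{R'}\|_{L^2}+\|\dot f^R-\dot f^{R'}\|_{L^2}\les R^{-1}+\Delta.
\]
Then \eqref{L1} with $a=0$ yields $\Delta(t)\les R^{-1}+|\int_0^t\Delta|$. By Gronwall's inequality and interpolation, $\psi^R$ and $\zeta^R$ converge in $C([-T,T];\h^a)$ for all $a$. The limits satisfy \eqref{MF} and
\begin{equation}\label{zeta}
\zeta=h\psi\in C(\R;\h^\infty),\qquad(\dt+ih)\zeta=\dot h\psi\quad\text{in the mild sense},\qquad\dot h=A(\dot f).
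\end{equation}
In particular, $H_0\psi=\zeta-A(f)\psi\in\h^\infty$.

For two mild solutions in $C(\R;\h^1)$, the bound \eqref{W2} gives $\|f-f'\|_{L^2}\les\|\psi-\psi'\|$ on bounded time intervals. Since $A(f)$ is symmetric, $|\frac d{dt}\|\psi-\psi'\|^2|\les\|\psi-\psi'\|^2$, and uniqueness follows. Finally, Lemma \ref{LEM:lin} with $X=e^{itH_0}A(f)e^{-itH_0}$ provides $e^{itH_0}U(t)$.
\end{proof}

By interpolation and duality, $U(t)$ and $U(t)^*$ also act on $\h^a$ for every real $a$.

\section{Large $N$ expansion of the dynamics}

In this section we work in the interaction picture of $U(t)^{\otimes N}$. Accordingly, $p=|\psi_0\rangle\langle\psi_0|$ and $q=1-p$ do not depend on time. We fix $r\ge0$ and call the first $r$ components \emph{tagged}.

\subsection{Law of large numbers}

Let $\mathcal G$ be the symmetric Fock space over $\h$, with vacuum $\mathbf 1$, creation and annihilation operators $b^*$ and $b$, and number operator $\NN$. On $\h^{\otimes r}\otimes\mathcal G$, set
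\[
\bM=1+\La_1+\dots+\La_r+d\Gamma(\La),\qquad\XX=\ker b(\psi_0),\qquad\Ss=\XX\cap C^\infty(\bM).
\]
Thus $\XX$ is $\h^{\otimes r}$ tensored with the Fock space over $q\h$.

Let $S$ be a continuous map from the smooth vectors of $\h^{\otimes(r+k)}$ to those of $\h^{\otimes(r+l)}$. It defines a \emph{normal-ordered operator}, which annihilates $k$ bosons, applies $S$, and creates $l$ bosons. On the $n$-boson sector, this operator is $S\otimes1$, followed by a symmetrization and a factor $O((1+n)^{(k+l)/2})$. Since $\NN\le\bM$, it is continuous on $C^\infty(\bM)$.

For $\chi\in\h^{\otimes r}$ and $u_1,\dots,u_n\in q\h$, define
\begin{equation}\label{J1}
J_N\big(\chi\otimes b^*(u_1)\cdots b^*(u_n)\mathbf 1\big)=N^{-\frac n2}\sum_{\substack{r<i_1,\dots,i_n\le N\\ \text{distinct}}}\chi\otimes u_1^{(i_1)}\otimes\dots\otimes u_n^{(i_n)}\otimes\psi_0^{\rm rest}.
\end{equation}
Here $u_l$ is placed on the component $i_l$, and $\psi_0$ is placed on all other untagged components. The first lemma expresses the square root gain in each summation.

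\begin{lemma}\label{LEM:J1}
The map $J_N$ extends to a contraction from $\XX$ to $\h^{\otimes N}$. We have $J_N^*J_N=w_N(\NN)$, where
\[
w_N(n)=N^{-n}(N-r)_n\in[0,1],\qquad 1-w_N(n)\le(n+r)^2/N.
\]
For fixed $N$, it maps $\Ss$ continuously into the smooth vectors.
\end{lemma}

\begin{proof}
Since $u_l\perp\psi_0$, terms of \eqref{J1} with different sets $\{i_1,\dots,i_n\}$ are orthogonal, also for different $n$. For a given set, the sum over orderings is $\sqrt{n!}$ times the $n$-boson wave function. There are $\binom{N-r}n$ sets, which gives the formula for $w_N$. The inequality follows from $w_N(n)=\prod_{i<n}(1-\frac{r+i}N)$. The last claim holds because only $n\le N-r$ contributes.
\end{proof}

Next, let $S$ be continuous on the smooth vectors of $\h^{\otimes k}$. We split $\sum S_{j_1\cdots j_k}$, summed over distinct indices in $\{1,\dots,N\}$, into finitely many \emph{pieces}. To specify a piece, we first choose $k_*$ legs and place them on distinct tagged components. The other legs are summed over the untagged components. We then insert $1=p+q$ on both sides of each of these other legs. This gives it one of the four types $p\cdot p$, $q\cdot p$, $p\cdot q$, $q\cdot q$. Let $k_0,k_+,k_-,k_=$ be the numbers of legs of these types, and put $\nu=k_++k_-+2k_=$.

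\begin{lemma}\label{LEM:J2}
On $\Ss$, the product of a piece with $J_N$ equals
\begin{equation}\label{J2}
J_N\,N^{\frac{k_+-k_-}2}\,(N-r-\NN)_{k_0+k_-}\,\mathbf S.
\end{equation}
Here $\mathbf S$ is the normal-ordered operator, independent of $N$, obtained by pairing each $p$ with $\psi_0$ and each $q$ with $b^*$ or $b$. It creates $k_++k_=$ bosons and annihilates $k_-+k_=$ bosons. The factor in front of $\mathbf S$ is $N^{k-k_*-\nu/2}$ times a polynomial in $1/N$ with constant term $1$.
\end{lemma}

\begin{proof}
By density, it suffices to apply the piece to \eqref{J1} with smooth $\chi$ and $u_l$. A leg with $q$ on the right must sit on one of the components $i_1,\dots,i_n$. The sum over these choices is the action of the annihilation operators in $\mathbf S$. A leg with $p$ on the right must sit on a component that carries $\psi_0$.

In the output, the untouched $u_l$ and the legs with $q$ on the left occupy $n'=n+k_+-k_-$ distinct components. These are summed as in \eqref{J1}. The $k_0+k_-$ legs with $p$ on the left occupy distinct components among the remaining $N-r-n'$, and the output does not depend on which ones. This gives the factor $(N-r-n')_{k_0+k_-}$. The change of normalization from $N^{-n/2}$ to $N^{-n'/2}$ gives the power of $N$.

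If $n>N-r$, then both sides vanish, because either $n'>N-r$ or the falling factorial is zero. The last claim follows from $k_0+\frac12(k_++k_-)=k-k_*-\frac\nu2$.
\end{proof}

\subsection{Expansion of the propagator}

In the interaction picture, the generator of the dynamics is
\[
\wt V_N(t)=(U(t)^*)^{\otimes N}\Big(V_N-\sum_jA(f(t))_j\Big)U(t)^{\otimes N}.
\]
Its leading part will be the quadratic operator
\[
\bH(t)=\frac12\int gP''(\s)\,\wick{\big(b^*(u_x)+b(u_x)\big)^2}\,dx,\qquad u_x=qU(t)^*A(x)\psi(t).
\]
More precisely, let $W'=W_{(1,1)}(gP''(\s))$. Then $\bH$ is the sum of $d\Gamma(K_1)$, the pair creation operator with kernel $K_2$, and the adjoint of the latter, where
\[
\jb{v',K_1v}=\jb{Uqv'\otimes\psi,\,W'(\psi\otimes Uqv)},\qquad K_2=\tfrac12(qU^*)^{\otimes2}W'(\psi\otimes\psi).
\]

By \eqref{W1} and Theorem \ref{THM:1}, the operators $\La^aK_1\La^a$ are bounded for all $a$, and $K_2$ is a smooth vector. Both are strongly continuous in $t$. Commuting $\bH$ with $\bM$ replaces $K_1$ by $[\La,K_1]$ and $K_2$ by $\pm(\La_1+\La_2)K_2$. Hence every $\ad_{\bM}^j(\bH)$ is bounded relative to $1+\NN\le\bM$, and Lemma \ref{LEM:lin} yields a propagator $\bU_0(t,s)$.

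By uniqueness, $\bU_0$ acts trivially on the tagged components and commutes with $(-1)^\NN$ and $b(\psi_0)$. In particular, it preserves $\Ss$. We say that an operator \emph{has parity $l$} if it commutes with $(-1)^\NN$ for even $l$, and anticommutes with it for odd $l$.

\begin{proposition}\label{PROP:gen}
There are continuous real functions $\theta_0,\theta_1$ and finitely many operators $\bL_l(t)$ on $\Ss$, all independent of $N$, such that
\[
\wt V_N(t)J_N=J_N\Big(N\theta_1(t)+\theta_0(t)+\bH(t)+\sum_{l\ge1}N^{-\frac l2}\bL_l(t)\Big).
\]
The operator $\bL_l(t)$ is continuous on $\Ss$, is strongly continuous in $t$, and has parity $l$.
\end{proposition}

\begin{proof}
Expand the $d$th power in \eqref{HN} and group equal indices. The Wick product factorizes over distinct components. Hence $V_N$ is a finite combination of terms
\[
N^{1-d}\sum_{j_1,\dots,j_k\text{ distinct}}W_{\vec d}(g)_{j_1\cdots j_k},\qquad d_1+\dots+d_k=d.
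\]
We call the term with $k=d$ \emph{principal}; its coefficient is $\ld_d$. We also count $-\sum_jA(f)_j$ as a principal term, with $d=1$.

Conjugate by $U(t)$ and apply Lemma \ref{LEM:J2}. Each piece becomes a finite sum of powers of $N$, the highest of which is
\[
N^{1-(d-k)-k_*-\nu/2}.
\]
The other powers differ from it by integers, and the piece has parity $\nu$. This gives all the claims for negative powers of $N$. It remains to identify the non-negative powers.

The power $N$ comes from principal pieces with $k_*=\nu=0$. They give the real number $\theta_1=\int gP(\s)-\int f\s$.

Next, consider principal pieces in which exactly one leg is tagged or not of type $p\cdot p$. The other $d-1$ legs each give a factor $\s$, and there are $d$ choices of the exceptional leg. At leading order, the sum of these pieces is therefore built from the one-leg operator
\[
\sum_dd\ld_dA(g\s^{d-1})-A(f)=0.
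\]
Thus the power $N^{1/2}$ is absent. So are the contributions to $N^0$ with $k_*=1$ or $k_==1$.

Three contributions to $N^0$ remain.
\begin{itemize}
\item Principal pieces with two legs of type $q\cdot p$ or $p\cdot q$. There are $\binom d2$ choices of these legs, and the sum is $\bH(t)$.
\item Pieces with $k=d-1$ and $k_*=\nu=0$. These are real scalars.
\item The second term of the principal pieces with $k_*=\nu=0$, which comes from
\[
N^{1-d}(N-r-\NN)_d=N-d(r+\NN)-\tbinom d2+O(N^{-1}).
\]
The total coefficient of $r+\NN$ is $-\int g\s P'(\s)+\int f\s=0$, and a real scalar is left.
\end{itemize}
The scalars add up to $\theta_0$.
\end{proof}

Let $\vartheta_N(t)=\int_0^t(N\theta_1+\theta_0)$, and define the unitary operators
\[
\UU_N(t,s)=e^{i\vartheta_N(t)-i\vartheta_N(s)}\,(U(t)^*)^{\otimes N}e^{-i(t-s)H_N}U(s)^{\otimes N}.
\]
For $l\ge1$, define recursively
\begin{equation}\label{rec}
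\bU_l(t,s)=-i\int_s^t\bU_0(t,t')\sum_{j=1}^l\bL_j(t')\bU_{l-j}(t',s)\,dt'.
\end{equation}
Then $\bU_l$ is continuous on $\Ss$, locally uniformly in $(t,s)$, and has parity $l$.

\begin{proposition}\label{PROP:prop}
For $L\ge0$, $|t|,|s|\le T$, and $\Phi$ in a bounded subset of $\Ss$,
\[
\Big\|\UU_N(t,s)J_N\Phi-J_N\sum_{l=0}^LN^{-\frac l2}\bU_l(t,s)\Phi\Big\|\les_LN^{-\frac{L+1}2}.
\]
\end{proposition}

\begin{proof}
Let $\Phi^L(t)=\sum_{l\le L}N^{-l/2}\bU_l(t,s)\Phi$. By \eqref{rec},
\[
i\dt\Phi^L=\Big(\bH+\sum_{j\ge1}N^{-\frac j2}\bL_j\Big)\Phi^L+E,\qquad E=-\sum_{\substack{l\le L\\ j+l>L}}N^{-\frac{j+l}2}\bL_j\bU_l\Phi.
\]
The last sum is finite, so $\|E\|\les N^{-(L+1)/2}$. By Proposition \ref{PROP:gen}, the function
\[
\Theta(t)=e^{-i\vartheta_N(t)}U(t)^{\otimes N}J_N\Phi^L(t)
\]
satisfies the hypothesis of Lemma \ref{LEM:Duh} with $F=e^{-i\vartheta_N}U^{\otimes N}J_NE$. By Lemma \ref{LEM:J1}, $\|F\|\le\|E\|$, and the claim follows.
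\end{proof}

\subsection{Proof of Theorem \ref{THM:2}}

Let $\Phi_*=\psi_0^{\otimes r}\otimes\mathbf 1$, so that $J_N\Phi_*=\psi_0^{\otimes N}$. Operators on the tagged components commute with $J_N$, $\NN$, and $\bU_0$.

\smallskip\noindent
(i) Write $\wt O^i=O^i_{\rm mf}(t_i)$. By the closed graph theorem and Theorem \ref{THM:1}, this operator is continuous on $\Ss$. The phases $\vartheta_N$ cancel, and the correlation function in \eqref{exp} equals
\[
\big\langle J_N\Phi_*,\ \UU_N(0,t_1)\,\wt O^1\,\UU_N(t_1,t_2)\cdots\wt O^n\,\UU_N(t_n,0)J_N\Phi_*\big\rangle.
\]
Apply Proposition \ref{PROP:prop} at order $2L+1$ to each propagator, from right to left. The errors keep their size, since the remaining factors are bounded uniformly in $N$. The vector on the right therefore equals
\[
J_N\sum_{l\le2L+1}N^{-\frac l2}\Phi_l+O(N^{-L-1}),\qquad
\Phi_l=\sum_{l_0+\dots+l_n=l}\bU_{l_0}(0,t_1)\,\wt O^1\cdots\wt O^n\,\bU_{l_n}(t_n,0)\Phi_*.
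\]
Since $w_N(0)=1$, we have $\jb{J_N\Phi_*,J_N\Phi_l}=\jb{\Phi_*,\Phi_l}$. This vanishes for odd $l$ by parity. Hence \eqref{exp} holds with $c_l=\jb{\Phi_*,\Phi_{2l}}$. In $\Phi_0$, the factors $\bU_0$ compose to the identity, which gives the stated value of $c_0$.

\smallskip\noindent
(ii) Let $O$ be any operator on $\h^{\otimes r}$ with $\|O\|\le1$, and put $\Xi_l=\bU_l(t,0)\Phi_*$. Proposition \ref{PROP:prop} with $L=1$ gives
\[
\Tr\big(O\gamma_N^{(r)}(t)\big)=\big\langle\Xi_0+N^{-\frac12}\Xi_1,\ O_{\rm mf}(t)w_N(\NN)(\Xi_0+N^{-\frac12}\Xi_1)\big\rangle+O(N^{-1}).
\]
The cross terms vanish by parity. By Lemma \ref{LEM:J1}, replacing $w_N(\NN)$ by $1$ costs $O(N^{-1})$. Since $\Xi_0=\psi_0^{\otimes r}\otimes\bU_0(t,0)\mathbf 1$, we are left with $\jb{\psi(t)^{\otimes r},O\psi(t)^{\otimes r}}+O(N^{-1})$, uniformly in $O$. This is the claimed bound.

For optimality, take $\h=\F$, $\psi_0=\Omega$, $P(y)=y^2$, and $g\not\equiv0$. Then $\psi(t)=\Omega$. By permutation symmetry and the inequality $\sum_jq_j\ge1-p^{\otimes N}$,
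\[
N\Tr\big(q\gamma_N^{(1)}(t)\big)\ge1-\big|\jb{\Omega^{\otimes N},e^{-itH_N}\Omega^{\otimes N}}\big|^2.
\]
By Proposition \ref{PROP:prop} with $r=0$, the right-hand side tends to $1-|\jb{\mathbf 1,\bU_0(t,0)\mathbf 1}|^2$. This is positive for small $t\ne0$, because $\bH(0)\mathbf 1$ is a non-zero two-boson vector. \qed

\subsection{Proof of Theorem \ref{THM:3}}

Let the observables be localized in $I$, and let $|t_i|\le T$. Take a bounded open interval $I'\supset\overline I+[-T,T]$. Choose $g=1$ on $I'$, and choose a regular $\psi_0$ that represents $\varrho$ on $\Al(I')$.

By finite propagation speed, the correlation function equals the one in \eqref{exp} for every $N$. Hence Theorem \ref{THM:2} applies. The coefficients of an asymptotic expansion are unique, so they do not depend on our choices.

In particular, for $|t|\le T$, the state $\jb{\psi(t),\,\cdot\,\psi(t)}$ on $\Al(I)$ does not depend on these choices. It determines $\s(t,\cdot)$ on $I$. Indeed, if $e_x^\delta$ is a compactly supported mollifier at $x$, then $\s(t,x)$ is the distributional limit of
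\[
\|\phi(e^\delta_x)\psi(t)\|^2-\|\phi(e_x^\delta)\Omega\|^2
\]
as $\delta\to0$, by the proof of Lemma \ref{LEM:W}. This proves the remaining claims. \qed

\section{Mean-field limit in the energy space}

Throughout this section, $P(y)=\frac\mu2y+\frac\ld4y^2$ and $|t|\le T$. The projections $p,q$ refer again to $\psi(t)$, and $\NN=\sum_jq_j$. Put
\[
W=W_{(1,1)}(g),\qquad Z=\int g\,\wick{\phi^4}\,dx,\qquad
\Wc=W-A(g\s)_1-A(g\s)_2+\int g\s^2dx.
\]
Then $p_1\Wc p_1=p_2\Wc p_2=0$, and expanding \eqref{HN} gives
\begin{equation}\label{V1}
\VV_N=\frac\ld{4N}\sum_{j\ne k}\Wc_{jk}+\frac1N\sum_jz_j,\qquad z=\frac\ld4Z-\frac\ld2A(g\s).
\end{equation}

\subsection{Preliminary estimates}

We begin with a law of large numbers for forms. The orthogonality argument is that of \cite{KP}.

\begin{lemma}\label{LEM:LLN}
Let $G\ge0$ be a form on $\h$. Let $S$ be a symmetric form on $\h\otimes\h$ with
\[
p_1Sp_1=p_2Sp_2=0,\qquad\pm S\le G_2,\qquad\|Sp_2\|\le b_0.
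\]
Then
\[
\pm\frac1N\sum_{j\ne k}S_{jk}\le\sum_k(qGq)_k+4b_0(1+\NN).
\]
\end{lemma}

\begin{proof}
The part $q_2Sq_2$ is bounded by the first term on the right. What remains is
\[
q_2Sp_2=q_1q_2Sp_2+p_1q_2Sp_2q_1
\]
and its adjoint. The second summand contributes at most
\[
\frac{b_0}N\sum_{j,k}\|q_k\Psi\|\|q_j\Psi\|\le b_0\jb{\Psi,\NN\Psi}.
\]
For the first summand, fix $j$ and put $X_k=q_kS_{jk}p_k$. For $k\ne l$, the operator $X_k$ commutes with $q_l$. Hence
\[
|\jb{X_k\Psi,X_l\Psi}|=|\jb{X_kq_l\Psi,X_lq_k\Psi}|\le b_0^2\|q_l\Psi\|\|q_k\Psi\|.
\]
It follows that $\|\sum_{k\ne j}X_k\Psi\|^2\le b_0^2N\jb{\Psi,(1+\NN)\Psi}$. Now pair with $N^{-1}q_j\Psi$, sum over $j$, and use the Cauchy--Schwarz inequality.
\end{proof}

The next lemma shows that the dangerous terms are controlled by finitely many field modes, up to a small multiple of $\La$. Let $S^0=p_1\Wc+\Wc p_1$.

\begin{lemma}\label{LEM:Y}
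For $\eps>0$, there are $C_\eps$ and real $e_1,\dots,e_n\in C_c^\infty(\R)$ with the following property. If
\[
Y_\eps=C_\eps\Big(1+\sum_{a\le n}\phi(e_a)^2\Big),\qquad G=\eps\La+Y_\eps,
\]
then for all $|t|\le T$,
\[
\pm A(f)\le G,\qquad\pm A(g\s)\le G,\qquad\pm S^0\le G_2.
\]
\end{lemma}

\begin{proof}
Let $\mathfrak k=H^{-1/2}(\R)$. The forms $A(f(t))$ and $A(g\s(t))$ are quadratic Wick polynomials in $\phi$, whose kernels range over a compact subset of $\mathfrak k^{\otimes2}$. The kernel of $W$ lies in $\mathfrak k^{\otimes4}$. By the proof of Lemma \ref{LEM:W}, the bound \eqref{W1} holds for such polynomials in terms of the norm of the kernel.

Project the kernels onto tensor powers of the span of $e_1,\dots,e_n$, where $\{e_a\}\subset C_c^\infty$ is an orthonormal basis of $\mathfrak k$. For large $n$, the remainders are uniformly small. They then contribute an arbitrarily small multiple of $\La$, respectively $\La_2$. For $W$, we use here that $p\La$ is bounded.

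The projected parts are finite combinations of $\wick{\phi(e_a)\phi(e_b)}$ and of tensor products of two such operators. Each $\wick{\phi(e_a)\phi(e_b)}$ is bounded in absolute value by $C(1+\sum_c\phi(e_c)^2)$, and $p\,\wick{\phi(e_a)\phi(e_b)}$ is a bounded operator. This proves the bounds for $A(f)$, $A(g\s)$, and $p_1W+Wp_1$. The other terms of $S^0$ are bounded operators and $-2p_1A(g\s)_2$, which is already covered.
\end{proof}

\subsection{Modulated energy}

Let $Y$ be a positive multiple of $Y_\eps$ plus a constant, to be fixed below. Set
\[
K=h+Y,\qquad Q=qKq-K=-pK-Kp+pKp.
\]
By Theorem \ref{THM:1}, $Q$ is a finite rank operator built from vectors in $\h^\infty$. We define the modulated energy
\begin{equation}\label{M1}
\MM_t=H_N+\sum_j(Y+Q)_j+\frac\ld4(N-1)\int g\s^2dx=\sum_j(qKq)_j+\VV_N.
\end{equation}
By Lemma \ref{LEM:Nel}\,(i), the first expression is a continuous form on the form domain of $H_N$.

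\begin{proposition}\label{PROP:coer}
One can choose $Y$ and $C$, independent of $N$, such that $\MM_t\ge\frac12\EE_t-C$ for $|t|\le T$.
\end{proposition}

\begin{proof}
By density, we may work on $C^\infty(H_{0,N})$. Let $G$ be as in Lemma \ref{LEM:Y}, and put $\mathbf G=\sum_j(qGq)_j$. Up to an exchange of the two legs in the last term, which does not affect the sum over $j\ne k$, we have
\[
\Wc=q_1q_2\Wc q_1q_2+S^0+q_2S^0q_2.
\]
By \eqref{W1}, $\|S^0p_2\|\le b_0$ with $b_0$ independent of $\eps$. By Lemmas \ref{LEM:LLN} and \ref{LEM:Y}, the last two terms contribute at least $-\frac\ld2\mathbf G-\ld b_0(1+\NN)$ to \eqref{V1}. The term $q_1q_2(\Wc-W)q_1q_2$ contributes at least $-\frac\ld2\mathbf G$.

The operator $Z-qZq$ is bounded, and $A(g\s)\le G\le2qGq+2pGp$. Hence $z-\frac\ld4qZq$ contributes at least $-\ld\mathbf G-C$.

What is left of $\VV_N$ is
\[
\VV^q=\frac\ld{4N}\Big(\sum_{j\ne k}q_jq_kW_{jk}q_jq_k+\sum_j(qZq)_j\Big).
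\]
This form commutes with every $q_j$. For $J\subset\{1,\dots,N\}$, let $\Psi_J=\prod_{j\in J}q_j\prod_{j\notin J}p_j\Psi$. Then
\[
\jb{\Psi,\VV^q\Psi}=\sum_{J\ne\emptyset}\frac{|J|}N\Big\langle\Psi_J,\frac\ld{4|J|}\int g\,\wick{\Big(\sum_{j\in J}\phi_j^2\Big)^2}\,dx\ \Psi_J\Big\rangle.
\]
Lemma \ref{LEM:Nel}\,(ii) with $n=|J|$ gives $\VV^q\ge-\eps\sum_j(q\bn q)_j-C\ge-\mathbf G-C$.

Finally, $h\ge H_0-G$. With $C_1=2+2\ld$, we have shown that
\[
\MM_t\ge\sum_j\big(q(H_0+Y-C_1G-\ld b_0)q\big)_j-C.
\]
Choose $\eps$ such that $C_1\eps\La\le\frac12(1+H_0)$, and take $Y=C_1Y_\eps+\ld b_0+1$.
\end{proof}

\begin{proposition}\label{PROP:der}
Let $\Psi\in D(H_N)$ be a unit vector, and let $\Psi(t)=e^{-itH_N}\Psi$. Then
\[
\Big|\frac d{dt}\jb{\Psi(t),\MM_t\Psi(t)}\Big|\les1+\EE_t[\Psi(t)].
\]
\end{proposition}

\begin{proof}
We differentiate the first expression in \eqref{M1}, writing $\jb{\,\cdot\,}$ for the expectation in $\Psi(t)$. The term $\jb{H_N}$ is constant.

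\smallskip\noindent
{\bf Step 1: the term $Y$.}
Since $V_N$ commutes with $\phi_j(e)$, we have $i[H_N,\phi_j(e)]=\pi_j(e)$ on $C^\infty(H_{0,N})$. By Lemma \ref{LEM:Nel}\,(i), both fields are bounded on the form domain of $H_N$. So the identity extends to $D(H_N)$ as an identity of forms. Hence $e^{itH_N}\phi_j(e)\Psi(t)$ is $C^1$, with derivative $e^{itH_N}\pi_j(e)\Psi(t)$. It follows that
\[
\frac d{dt}\jb{Y_j}=\jb{\dot Y_j},\qquad\text{where }\dot Y=i[H_0,Y]\text{ and }\pm\dot Y\les\La.
\]

\smallskip\noindent
{\bf Step 2: the term $Q$.}
Let $\chi,\chi'\in C(\R;\h^\infty)$ be mild solutions of $(\dt+ih)\chi=F$ and $(\dt+ih)\chi'=F'$, with $F,F'\in C(\R;\h^\infty)$. For $R=|\chi'\rangle\langle\chi|$, we claim that
\begin{equation}\label{R1}
\frac d{dt}\jb{R_j}=\Big\langle\big(|F'\rangle\langle\chi|+|\chi'\rangle\langle F|\big)_j+\frac\ld{2N}\sum_{k\ne j}i[\Wc_{jk},R_j]+\frac1Ni[z,R]_j\Big\rangle.
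\end{equation}
If $\chi$ and $\chi'$ are regular, we compute $i[H_N,R_j]$ on $C^\infty(H_{0,N})$ from \eqref{V1}. By \eqref{W1}, the result is a form bounded by $C_N(1+H_{0,N})$, so the formula extends to $D(H_N)$. In general, we replace $\chi$ and $\chi'$ by their images under $(1+\delta H_0)^{-1}$, integrate in time, and let $\delta\to0$. This proves \eqref{R1}.

By \eqref{zeta} and $[A(f),Y]=0$, the vector $K\psi$ is a mild solution with source $(\dot h+\dot Y)\psi$. We also have $\frac d{dt}\jb{\psi,K\psi}=\jb{\psi,(\dot h+\dot Y)\psi}$. Thus \eqref{R1} applies to each of the three terms of $Q$. For $Q$, the first term on the right-hand side of \eqref{R1} becomes
\[
q(\dot h+\dot Y)q-(\dot h+\dot Y).
\]

\smallskip\noindent
{\bf Step 3: the cancellation.}
Since $Q\psi=-K\psi$ and $Y$ commutes with $A(x)$,
\[
\jb{\psi,i[A(x),Q]\psi}=i\jb{h\psi,A(x)\psi}-i\jb{\psi,A(x)h\psi}=\dot\s(x).
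\]
Consequently, the symmetric form
\[
S=i[\Wc,Q_1]-A(g\dot\s)_2+\int g\s\dot\s\,dx
\]
satisfies $p_1Sp_1=p_2Sp_2=0$. By \eqref{W1}, we also have $\pm S\les\La_2$ and $\|Sp_2\|\les1$.

Recall that $\dot h=\frac\ld2A(g\dot\s)$. Therefore
\[
\frac\ld{2N}\sum_{j\ne k}i[\Wc_{jk},Q_j]=\frac\ld{2N}\sum_{j\ne k}S_{jk}+\Big(1-\frac1N\Big)\sum_j\dot h_j-\frac\ld2(N-1)\int g\s\dot\s\,dx.
\]
The last term cancels the derivative of the scalar in \eqref{M1}. Adding the results of the three steps, we obtain
\[
\frac d{dt}\jb{\MM_t}=\Big\langle\sum_j\big(q(\dot h+\dot Y)q\big)_j+\frac\ld{2N}\sum_{j\ne k}S_{jk}+\frac1N\sum_j\big(i[z,Q]-\dot h\big)_j\Big\rangle.
\]
The first sum is bounded by $C\EE_t$, since $\pm(\dot h+\dot Y)\les\La\les1+H_0$. The second is bounded by $C(1+\EE_t)$, by Lemma \ref{LEM:LLN}. The same bound holds for the third, since $[z,Q]$ is bounded and $\pm\dot h\les1+q\La q$.
\end{proof}

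\subsection{Proof of Theorem \ref{THM:4}}

Propositions \ref{PROP:coer} and \ref{PROP:der} and Gronwall's inequality give
\[
\EE_t[\Psi_N(t)]\le C_T\big(C+\jb{\Psi_N,\MM_0\Psi_N}\big)
\]
for unit vectors in $D(H_N)$. By density, this holds on the form domain of $H_N$. The second expression in \eqref{M1} shows that $\MM_0\le C\EE_0+\VV_N(0)$. This proves the first bound of the theorem. For $\Psi_N=\psi_0^{\otimes N}$, we have $\EE_0[\Psi_N]=0$, and \eqref{V1} gives $\jb{\Psi_N,\VV_N(0)\Psi_N}=\jb{\psi_0,z\psi_0}$. So the hypothesis holds in this case.

Next, let $\eta$ be real with $\|\eta\|_{L^2}\le1$, and let $B=A(\eta)-\int\eta\s\,dx$. Then
\[
B=pBq+qBp+qBq,\qquad\|Bp\|\les1,\qquad\pm B\les\La.
\]
We average over the components and take the expectation in $\Psi_N(t)$. The term $qBq$ contributes $O(N^{-1}\EE_t)$. The other two terms contribute $O(N^{-1/2}\jb{\NN}^{1/2})$. Taking the supremum over $\eta$ gives the rate $N^{-1/2}$.

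For product data, $pBq+qBp$ is a bounded operator with zero expectation in $\psi(t)$. By Theorem \ref{THM:2}\,(ii), it contributes only $O(N^{-1})$. This completes the proof. \qed

\end{document}
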